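\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand\para{\par\medskip\refstepcounter{thm}\textbf{\thethm.}\ }
\newcommand\rem{\par\medskip\noindent\refstepcounter{thm}\textbf{Remark \thethm.}\ }
\newcommand\cO{\mathcal O}
\newcommand\cF{\mathcal F}
\newcommand\cE{\mathscr E}
\newcommand\cP{\mathscr P}
\newcommand\cN{\mathscr N}
\newcommand\cT{\mathscr T}
\newcommand\cR{\mathscr R}
\newcommand\cB{\mathscr B}
\newcommand\cH{\mathscr H}
\newcommand\fa{\mathfrak a}
\newcommand\fc{\mathfrak c}
\newcommand\bK{\mathbf K}
\newcommand\Ql{\bar{\mathbf Q}_l}
\newcommand\la{\lambda}
\newcommand\al{\alpha}
\newcommand\wt{\widetilde}
\newcommand\ul{\underline}
\newcommand\pr[2]{\langle #1,#2^\vee\rangle}
\newcommand\reg{\mathrm{reg}}
\DeclareMathOperator\Hom{Hom}
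\DeclareMathOperator\RHom{RHom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\End{End}
\DeclareMathOperator\IC{IC}
\DeclareMathOperator\Coh{Coh}
\DeclareMathOperator\Tr{Tr}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\title[Purity of character sheaves]{Purity of character sheaves and\\
generalized Green functions in bad characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the character sheaves of a connected reductive group, and the
intersection cohomology complexes of all equivariant local systems on its
unipotent classes, are pointwise pure and have cohomology in degrees of one
parity, in every positive characteristic. In good characteristic this is due to
Lusztig. As an application, the Lusztig--Shoji algorithm computes local
intersection cohomology for every block of the generalized Springer
correspondence, including the blocks which exist only at bad primes.
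\end{abstract}
\maketitle

\begin{center}{\sc Introduction}\end{center}
\medskip

Let $G$ be a connected reductive group over an algebraic closure $k$ of
$\mathbf F_p$. The generalized Springer correspondence [L1] divides into blocks
the pairs $(C,\cE)$, where $C$ is a unipotent class and $\cE$ an irreducible
equivariant local system on $C$. In [L2, \S24], Lusztig extended an algorithm of
Shoji so as to compute the traces of Frobenius on the stalks of
$\IC(\bar C,\cE)$, and hence the generalized Green functions. For good $p$ he
proved more. The stalks are pure and vanish in odd degrees, so the algorithm
gives their dimension in each degree. His proof, like Springer's earlier one for
Springer fibres [Spr], contracts a transversal slice by a one-parameter
subgroup. The integral results of [DLP] also start from an
$\mathfrak{sl}_2$-triple. These methods are not available when $p$ is bad.

For bad $p$ the algorithm remains valid, by the cleanness theorem [L3]. Shoji
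[S2] showed that its output is polynomial in $q$, and identified it for
symplectic groups with Kostka functions attached to symbols; see also Geck [G].
These results concern alternating sums of traces. They do not exclude
cancellation between degrees, and [S2, Remark 5.10 (ii)] leaves purity aside. To
our knowledge, the extension of Lusztig's theorem to bad characteristic has
remained open.

In this paper we remove the restriction on $p$, for all pairs $(C,\cE)$ and for
all character sheaves (Theorem 6.1). It follows that the algorithm always
computes local intersection cohomology (Theorem 6.3). The main difficulty lies
in the blocks which exist only at bad primes, such as the block of $E_8$ in
characteristic $2$ with Levi subgroup $D_4$ and relative Weyl group $F_4$. Their
cuspidal local systems have monodromy of $p$-power order, and these blocks do
not occur in the cohomology of the Springer fibres of $G$.

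Our first step parallels the construction of Hall--Littlewood functions in
[S2, \S3]. There a fixed basis is orthogonalized block by block, and the
resulting dual families are recognized by a uniqueness property. In \S1 we apply
a similar procedure to the line bundles on the Grothendieck resolution, and in \S2 we
obtain tilting bundles from it. The central step is \S3. We enlarge the
endomorphism algebra of a tilting bundle by Demazure operators for
\emph{affine} reflections, so that the simple modules of the new algebra carry
the monodromy of the cuspidal local system. In \S4, $K$-theory then gives purity
for the exceptional groups. In \S5 we treat the classical groups by finding each
of their blocks inside the principal block of a larger group.

Several ingredients are adapted from earlier work. For Lie algebras, and under
restrictions on $p$, the orthogonalized line bundles are the exotic sheaves of
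Bezrukavnikov [B] (see also [MR]), and tilting bundles were built from
reflection functors by Bezrukavnikov and Mirkovi\'c [BM]; parabolic versions
appear in [P]. Weights are ordered by length in [vdK1], and moving the centre of
the order resembles the windows of [HS]. Vanishing of odd cohomology is deduced
from derived equivalences in [BMR] and [K]. The graded bimodules of 3.3 are
those of Abe [A], which were related to regular centralizers in [BR]. Lemma 5.2
is a form of the row removal of Kraft and Procesi [KP].

\section{Orthogonalization of line bundles}

\para
In \S\S1--2, $G$ is connected reductive with simply connected derived group. Fix
a Borel subgroup $B=TU$, and let the roots of $U$ be the negative ones. Let
$\Lambda$ be the character group of $T$, $\Phi$ the root system and $W$ the Weyl
group. We write $\mu\le\la$ if $\la-\mu$ is a sum of positive roots. Give
$V=\Lambda\otimes\mathbf R$ a $W$-invariant Euclidean norm. The group
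$\wt W=W\ltimes\Lambda$ acts on $V$, and $t_\nu$ denotes translation by $\nu$.

Put $X=X_G=G\times^BB$, where $B$ acts on itself by conjugation. This variety is
smooth, is projective over $G$, and has a $G$-invariant map to $T$. Put
$S=k[T]=\bigoplus_\la ke^\la$, and let $\cO(\la)$ be the line bundle on $X$
attached to $\la\in\Lambda$. We work in the bounded derived category of
$G$-equivariant coherent sheaves on $X$, and all functors are derived. The
symbol $\RHom$ refers to this category. A subscript, as in $\Ext_X$, means that
the equivariance is forgotten.

The complex $\RHom(\cO(\la),\cO(\mu))$ is computed by the $T$-invariants of the
normalized Hochschild complex of $U$, with terms
$(k_{\mu-\la}\otimes k[B]\otimes(k[U]/k)^{\otimes i})^T$. Here
$k[B]=S\otimes k[U]$, and the weights of $k[U]/k$ are $>0$ and have finite
multiplicity. Hence
\par\medskip\noindent
(1.1.1) \ $\RHom(\cO(\la),\cO(\mu))$ is a perfect complex of $S$-modules. It is
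zero unless $\mu\le\la$, and it is $S$ if $\mu=\la$.
\par\medskip
For $\Sigma\subset\Lambda$, let $D_\Sigma$ be the thick subcategory generated by
the $\cO(\mu)$, $\mu\in\Sigma$, and put $D=D_\Lambda$. We write
$\cF\equiv\cF'\bmod\Sigma$ if $\cF$ and $\cF'$ are isomorphic in $D/D_\Sigma$.

\begin{lem}
Let $\Sigma$ be finite, and let $\la,\mu\notin\Sigma$.
\begin{enumerate}
\item There are objects $\Delta(\Sigma,\la)$, $\nabla(\Sigma,\la)$ of $D$,
unique up to isomorphism, which are congruent to $\cO(\la)$ mod $\Sigma$ and
satisfy
$\RHom(\Delta(\Sigma,\la),D_\Sigma)=0=\RHom(D_\Sigma,\nabla(\Sigma,\la))$.
\item The complex
\[
\RHom(\Delta(\Sigma,\la),\cO(\mu))\simeq
\RHom(\Delta(\Sigma,\la),\nabla(\Sigma,\mu))\simeq
\RHom(\cO(\la),\nabla(\Sigma,\mu))
\]
has the properties stated in {\rm(1.1.1)}.
\end{enumerate}
\end{lem}

\begin{proof}
We show by induction on $|\Sigma|$ that $D_\Sigma$ is admissible, and that
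(1.1.1) holds in $D/D_\Sigma$ for $\la,\mu\notin\Sigma$. Suppose this is known
for $\Sigma$, and let $E$ be the image of $\cO(\nu)$ in $D/D_\Sigma$, where
$\nu\notin\Sigma$. The functor $-\otimes_SE$ on perfect complexes is fully
faithful and has both adjoints. So $D_{\Sigma\cup\{\nu\}}$ is admissible, and
dividing by $E$ replaces $\RHom(\cF,\cF')$ by the cone of
\[
\RHom(\cF,E)\otimes_S\RHom(E,\cF')\longrightarrow\RHom(\cF,\cF').
\]
For $\cF=\cO(\la)$ and $\cF'=\cO(\mu)$ with $\la,\mu\ne\nu$, the first term
vanishes unless $\mu<\nu<\la$. This completes the induction. Both orthogonals of
$D_\Sigma$ map equivalently onto $D/D_\Sigma$, which gives (i). Each complex in
(ii) is $\RHom(\cO(\la),\cO(\mu))$ computed in $D/D_\Sigma$.
\end{proof}

\para
Let $\al$ be a simple root and $P_\al\supset B$ its minimal parabolic subgroup.
The map $\pi:X\to X_\al=G\times^{P_\al}P_\al$ factors through $G\times^BP_\al$.
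The first factor is the inclusion of the zero scheme of a section of $\cO(\al)$.
The second is a $\mathbf P^1$-bundle $f$ with relative canonical bundle
$\cO(-\al)$. Thus $\pi^!=\pi^*$, so $\pi_*$ is adjoint to $\pi^*$ on both sides,
and there is a distinguished triangle
\begin{equation*}\tag{1.3.1}
f_*\cO(\la-\al)\to f_*\cO(\la)\to\pi_*\cO(\la).
\end{equation*}
Put $\Xi_\al=\pi^*\pi_*$. By (1.3.1) with $\la=0$, the cone of
$\mathrm{id}\to\pi_*\pi^*$ is the identity functor. Composing the unit
$\mathrm{id}\to\Xi_\al$ with the map to this cone gives
$\pi_*\to\pi_*\pi^*\pi_*\to\pi_*$. On Fourier--Mukai kernels, this is
multiplication by a function on $X$. The function is invertible where $\pi$ is a
finite double cover. That is the case outside codimension two, so it is
invertible everywhere. These two facts say that $\pi^*$ is spherical
[AL, Theorem 5.1]. Therefore the counit and the unit fit into triangles
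\begin{equation*}\tag{1.3.2}
\Psi_\al\to\Xi_\al\to\mathrm{id},\qquad
\mathrm{id}\to\Xi_\al\to\Psi_\al^{-1},
\end{equation*}
where $\Psi_\al$ is an autoequivalence, with or without equivariance.

\begin{lem}
Put $s=s_\al$. Assume that $n=\pr\la\al\ge0$, and put
$I=\{\la-j\al\mid0<j<n\}$. The functors $\Psi_\al^{\pm1}$ preserve $D$, and
\begin{enumerate}
\item $\Psi_\al\cO(\la)\equiv\cO(s\la)$ and
$\Psi_\al^{-1}\cO(s\la)\equiv\cO(\la)\bmod I$;
\item $\Psi_\al^{-1}\cO(\la)\equiv\cO(s\la)\bmod I\cup\{\la\}$, and
$\Psi_\al\cO(s\la)\equiv\cO(\la)\bmod I\cup\{s\la\}$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\pr\mu\al\ge0$, then $\pi^*f_*\cO(\mu)$ is an iterated extension of
$\cO(\mu),\cO(\mu-\al),\dots,\cO(s\mu)$. If $\pr\mu\al<0$, it is an iterated
extension of $\cO(\mu+\al)[-1],\dots,\cO(s\mu-\al)[-1]$, and is zero for
$\pr\mu\al=-1$. By (1.3.1), $\Xi_\al\cO(\mu)$ is therefore generated by line
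bundles on the $\al$-string from $\mu$ to $s\mu$. So $D$ and $D_I$ are stable
under $\Psi_\al^{\pm1}$, and in (i) we need only prove the first congruence.

If $n=0$, then $\cO(\la)$ comes from $X_\al$, and $\Psi_\al\pi^*\simeq\pi^*$. If
$n>0$, then $\pi^*f_*\cO(\la-\al)\in D_I$. Hence $\Psi_\al\cO(\la)$ is congruent
mod $I$ to the kernel of $\pi^*f_*\cO(\la)\to\cO(\la)$, and so to $\cO(s\la)$.
Finally (ii) follows from (i), because $\Psi_\al\cF$ and $\Psi_\al^{-1}\cF$ are
isomorphic modulo $\cF$ by (1.3.2).
\end{proof}

\para
For $x\in V$ and $\la\in\Lambda$, put
\[
\Sigma(x,\la)=\{\mu\in\Lambda: |\mu-x|<|\la-x|\},
\]
and write $\Delta^x_\la=\Delta(\Sigma(x,\la),\la)$ and
$\nabla^x_\la=\nabla(\Sigma(x,\la),\la)$. We call $x$ regular if
$\pr x\beta\notin\mathbf Z$ for all $\beta\in\Phi$. The alcoves are the
components of the set of regular points.

A \emph{move} at $x$ is either a translation $t_\nu$ together with the functor
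$\cO(\nu)\otimes-$, or a simple reflection $s_\al$ with $0<\pr x\al<1$ together
with the functor $\Psi_\al$. Suppose that a succession of moves starting at $x$
has product $w\in\wt W$. We then call the composite functor a \emph{lift} of $w$
at $x$, and denote it by $\dot w$. A regular point can be translated into the
strip $0<\pr\cdot\al<1$ for any simple $\al$. So every $w$ has a lift at every
regular point.

\begin{prop}
Let $x$ be regular.
\begin{enumerate}
\item If $\dot w$ is a lift at $x$, then
$\dot w\Delta^x_\la\simeq\Delta^{wx}_{w\la}$ and
$\dot w\nabla^x_\la\simeq\nabla^{wx}_{w\la}$.
\item $\RHom(\Delta^x_\la,\nabla^x_\mu)=0$ if $\la\ne\mu$.
\item $\Delta^x_\la$ and $\nabla^x_\la$ depend only on the alcove of $x$.
\item $\nabla^x_\la=\cO(\la)$ if $\la-x$ is dominant, and
$\Delta^x_\la=\cO(\la)$ if $x-\la$ is dominant.
\end{enumerate}
\end{prop}

\begin{proof}
(i) This is clear for translations. Let $0<a=\pr x\al<1$, and use the notation
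of Lemma 1.4. Along an $\al$-string, $|\mu-x|$ is an increasing function of
$|\pr\mu\al-a|$. Since $n-2+a<n-a$, we have $I\subset\Sigma(x,\la)$. If $n>0$,
we also have $I\cup\{\la\}\subset\Sigma(x,s\la)$. As $sI=I$, Lemma 1.4 gives,
for every $\mu\in\Lambda$,
\[
\Psi_\al\cO(\mu)\equiv\cO(s\mu)\bmod\Sigma(sx,s\mu),\qquad
\Psi_\al^{-1}\cO(s\mu)\equiv\cO(\mu)\bmod\Sigma(x,\mu).
\]
Thus $\Psi_\al$ maps $D_{\Sigma(x,\mu)}$ onto $D_{\Sigma(sx,s\mu)}$, and (i)
follows from the uniqueness in Lemma 1.2.

(ii) If $|\la-x|\ne|\mu-x|$, then either $\Delta^x_\la\in D_{\Sigma(x,\mu)}$ or
$\nabla^x_\mu\in D_{\Sigma(x,\la)}$, and we are done. Otherwise non-vanishing
implies $\mu\le\la$, by Lemma 1.2 (ii). By (i) it also implies
$w_0\mu\le w_0\la$, where $w_0$ is the longest element of $W$. Hence $\la=\mu$.

(iii) Fix $\la$. For $x'$ near $x$, the set $\Sigma(x',\la)$ is obtained from
$\Sigma(x,\la)$ by adding some $\mu\ne\la$ with $|\mu-x|=|\la-x|$. By (ii) and
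Lemma 1.2 (ii), $\Delta^x_\la$ and $\nabla^x_\la$ have the properties defining
$\Delta^{x'}_\la$ and $\nabla^{x'}_\la$. So both are locally constant in $x$.

(iv) If $\la-x$ is dominant and $\mu\ge\la$, then $|\mu-x|\ge|\la-x|$. Hence
$\RHom(D_{\Sigma(x,\la)},\cO(\la))=0$ by (1.1.1). The other case is symmetric.
\end{proof}

\rem
The families $\Delta^x_\la$ and $\nabla^x_\la$ are analogues of the functions
$P^\pm$ in [S2, Proposition 3.6]. Line bundles replace Schur functions, and
spheres around $x$ replace similarity classes. Because of the uniqueness, we
never need braid relations among the $\Psi_\al$.

\section{Tilting bundles attached to alcoves}

\para
For an alcove $\fa$, write $\Delta^\fa_\la$, $\nabla^\fa_\la$ for the objects
attached to any $x\in\fa$. Let $\cP_\fa$ be the closure under extensions of the
objects $\nabla^\fa_\la[i]$, $i\ge0$. Let $\cN_\fa$ be that of the objects
$\Delta^\fa_\la[-i]$, $i\ge0$. Put $\cT_\fa=\cP_\fa\cap\cN_\fa$. A lift of $w$
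at $\fa$ carries these three categories onto those of $w\fa$.

\begin{lem}
Let $\fa,\fa'$ be adjacent alcoves and $s\in\wt W$ the reflection in their
common wall. Let $\beta$ be the positive root orthogonal to the wall, and assume
that $\beta^\vee$ is larger on $\fa$ than on $\fa'$.
\begin{enumerate}
\item $\cP_\fa\subset\cP_{\fa'}$ and $\cN_{\fa'}\subset\cN_\fa$.
\item There are a simple root $\al$ and a lift $\dot w$, with
$wsw^{-1}=s_\al$, such that $\Xi_s=\dot w^{-1}\Xi_\al\dot w$ preserves $\cT_\fa$
and $\cT_{\fa'}$. Only simple roots in the support of $\beta$ are used.
\item $\cT_\fa$ and $\cT_{\fa'}$ generate the same thick subcategory.
\end{enumerate}
\end{lem}

\begin{proof}
If $\beta$ is not simple, choose a simple root $\gamma$ with
$\pr\beta\gamma>0$. After a translation both alcoves lie in the strip
$0<\pr\cdot\gamma<1$. The move $s_\gamma$ then replaces $\beta$ by a positive
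root of smaller height. Repeating this and translating once more defines
$\dot w$. So we may assume that $\beta=\al$ is simple and $s=s_\al$. Then
$\Psi=\Psi_\al$ is a lift of $s$ at $\fa$, and $\fa'=s\fa$.

Let $\pr\la\al\ge0$. We claim that
\begin{equation*}\tag{2.2.1}
\nabla^\fa_\la\simeq\nabla^{\fa'}_\la,\qquad
\Delta^\fa_{s\la}\simeq\Delta^{\fa'}_{s\la}.
\end{equation*}
Choose $y$ generic in the common wall, so that $\la$ and $s\la$ are the only
weights at distance $|\la-y|$ from $y$. For $x$ near $y$, the set
$\Sigma(x,\la)$ equals $\Sigma(y,\la)$, except that $s\la$ may be added if
$s\la\ne\la$. In that case $s\la<\la$, so
$\RHom(\cO(s\la),\nabla^y_\la)=0$ by Lemma 1.2 (ii). Hence
$\nabla^x_\la\simeq\nabla^y_\la$ on both sides of the wall. Likewise
$\Delta^x_{s\la}\simeq\Delta^y_{s\la}$. This proves (2.2.1).

Put $\cF=\nabla^\fa_\la$. Then $\cF$ and $\Psi\cF=\nabla^{\fa'}_{s\la}$ lie in
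$\cP_{\fa'}$. By (1.3.2), $\nabla^\fa_{s\la}=\Psi^{-1}\cF$ is an iterated
extension of $\Psi\cF$, $\cF$ and $\cF[1]$. Thus $\cP_\fa\subset\cP_{\fa'}$.
Next put $\cF=\Delta^{\fa'}_{s\la}$. Then $\cF$ and
$\Psi^{-1}\cF=\Delta^\fa_\la$ lie in $\cN_\fa$, and
$\Delta^{\fa'}_\la=\Psi\cF$ is an iterated extension of $\cF[-1]$, $\cF$ and
$\Psi^{-1}\cF$. This proves (i).

We have $\Psi\cP_\fa=\cP_{\fa'}$ and $\Psi\cN_\fa=\cN_{\fa'}$. So by (i),
$\Psi^{-1}$ preserves $\cP_\fa$ and $\cP_{\fa'}$, while $\Psi$ preserves
$\cN_\fa$ and $\cN_{\fa'}$. By (1.3.2), $\Xi_\al$ preserves all four, which
gives (ii). By (1.3.2) again, the thick subcategory generated by $\cT_\fa$ is
stable under $\Psi^{\pm1}$. Since $\cT_{\fa'}=\Psi\cT_\fa$, we obtain (iii).
\end{proof}

\begin{lem}
If $\nu$ is dominant, then $H^i(X,\cO(\nu))=0$ for $i>0$.
\end{lem}

\begin{proof}
The group in question is $H^i(B,k[B]\otimes k_\nu\otimes k[G])$. The kernel of
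$Z(G)^0\times G_{\rm der}\to G$ is diagonalizable, so $k[B]$ is a direct summand
of $k[Z(G)^0]\otimes k[B\cap G_{\rm der}]$. Thus we may assume $G$ semisimple.
Let $P(\la)$ be the dual Joseph modules and $Q(\la)$ the minimal relative
Schubert modules. A filtration by modules $P(\la)$ is called excellent. The
following facts hold in every characteristic.
\begin{itemize}
\item The $B\times B$-module $k[B]$ has a filtration with quotients
$P(\la)\boxtimes Q(-\la)$ ([vdK1, 1.13], [BP, \S4]).
\item $H^i(B,P(\la)\otimes Q(\mu))=0$ for $i>0$ ([vdK1], [vdK2, Ch.~3]).
\item Having an excellent filtration is preserved by tensoring with $k_\nu$, or
with a $G$-module having a good filtration, such as $k[G]$ (Mathieu [M]; see
[vdK2, Ch.~5, 6]).
\end{itemize}
Hence $k[B]\otimes k_\nu\otimes k[G]$ is filtered by acyclic $B$-modules.
\end{proof}

\begin{thm}
Let $\fa$ be an alcove. The objects of $\cT_\fa$ are vector bundles, and
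$\Ext_X^i(\cF,\cF')=0$ for $\cF,\cF'\in\cT_\fa$ and $i>0$. Some $E\in\cT_\fa$
generates the derived category $D_{\rm qc}(X)$ of quasi-coherent sheaves, and so
is a tilting bundle.
\end{thm}

\begin{proof}
We first show that
\begin{equation*}\tag{2.4.1}
\Ext^i_X(\Delta^\fa_\la,\nabla^\fa_\mu)=0\qquad(i>0).
\end{equation*}
After applying a lift, we may assume that $\la=0$ and that $\fa$ is dominant.
Then $\Delta^\fa_0=\cO$ by Proposition 1.6 (iv). Let $\fa_0$ be the fundamental
alcove. Along a minimal gallery from $\fa$ to $\fa_0$, Lemma 2.2 (i) gives
$\cP_\fa\subset\cP_{\fa_0}$. So it suffices to treat
$\Ext^i_X(\cO,\nabla^{\fa_0}_\mu)$. Take $x\in\fa_0$ close to $0$, and $w\in W$
with $w(\mu-x)$ dominant. A lift of $w$ at $x$ sends $\cO=\Delta^x_0$ to $\cO$,
and $\nabla^x_\mu$ to $\cO(w\mu)$. Since $w\mu$ is dominant, Lemma 2.3 gives
(2.4.1). Hence $\Ext_X^i(\cN_\fa,\cP_\fa)=0$ for $i>0$.

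Let $\varpi$ be strictly dominant, so that $\cO(\varpi)$ is ample. For large $j$
we have $\cO(j\varpi)\in\cP_\fa$ and $\cO(-j\varpi)\in\cN_\fa$. If
$\cF\in\cT_\fa$, then $\cF\otimes\cO(j\varpi)$ and
$\cF^\vee\otimes\cO(j\varpi)$ therefore have no cohomology in positive degrees.
By Serre's theorem, the complexes $\cF$ and $\cF^\vee$ lie in degrees $\le0$.
Thus the derived fibres of $\cF$ lie in degree $0$, and $\cF$ is a vector
bundle.

By Lemma 2.2 (iii), the thick subcategory generated by $\cT_\fa$ is independent
of $\fa$. It contains every $\cO(\la)$, since
$\cO(\la)=\Delta^x_\la=\nabla^x_\la$ for $x$ near $\la$. Finitely many powers of
$\cO(\varpi)$ generate $D_{\rm qc}(X)$, so a finite direct sum of objects of
$\cT_\fa$ does too.
\end{proof}

\section{Algebras attached to the regular class of a Levi subgroup}

\para
Now let $G$ be semisimple and simply connected. Let $P=LU_P\supset B$ be a
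parabolic subgroup with $L\supset T$. We consider three cases, each with an
integer $m$ and an element $z\in Z(G)$.
\begin{itemize}
\item[(a)] $L=T$, $m=1$, $z=1$.
\item[(b)] $G$ is of exceptional type, $z=1$, and $(L,p,m)$ is one of
\[
(B_2,2,2),\quad(D_4,2,2),\quad(E_6,3,3),\quad(E_7,2,4).
\]
\item[(c)] $(G,L,p,m)$ is $(E_6,2A_2,2,3)$ or $(E_7,3A_1,3,2)$. The map
$Z(G)\to Z(L)/Z(L)^0$ is bijective, and $z$ generates $Z(G)$, which has order
$m$.
\end{itemize}
The results of \S\S1--2 apply to $L$, with the same $T$ and $V$. We mark its
data by a subscript $L$. Put $Z=G\times^PP$. The map $Z\to[L/L]$ to the adjoint
quotient stack is smooth, and $\tau:X_G\to Z$ is the pull-back of $X_L\to L$.

An \emph{$L$-functor} is a finite direct sum of composites of functors
$\cO(\nu)\otimes-$, $\Xi_\al$ and $\Psi_\al^{\pm1}$, where $\al$ is a simple
root of $L$. It acts both on $X_L$ and on $X_G$. The first action is given by an
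equivariant kernel on $X_L\times_LX_L$. By flat base change, the second is given
by the pull-back of this kernel to $X_G\times_ZX_G$.

\para
Let $\chi:L\to\fc=T/W_L$ be the Steinberg map, and $L^\reg$ the set of regular
elements. Let $T'\subset T$ be the common kernel of the fundamental weights
attached to the simple roots $\al$ of $L$, so that $T'\simeq L/L_{\rm der}$. Let
$U_\al$ be the root subgroup and $n_\al$ a representative of $s_\al$ in the
corresponding $SL_2$. For each $t\in T'$, the set $t\prod_\al U_\al n_\al$ is a
central translate of a Steinberg section of $L_{\rm der}$ [St]. Hence
$T'\prod_\al U_\al n_\al$ is the image of a section $\sigma:\fc\to L^\reg$ of
$\chi$, and it meets every regular class. In particular, $\chi$ is smooth on
$L^\reg$. The element $v=\sigma(\chi(1))$ is regular unipotent.

The action map $L\times\fc\to L^\reg$ is a surjection of smooth varieties with
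equidimensional fibres, so it is faithfully flat. Thus the centralizer $J$ of
$\sigma$ is a flat group scheme over $\fc$. By descent, $\sigma^*$ identifies
equivariant coherent sheaves on $L^\reg$ with coherent $J$-modules. We denote
the inverse functor by $M\mapsto\ul M$.

The parts of $X_L$ and $X_{L,\al}$ over $L^\reg$ are isomorphic to
$L^\reg\times_\fc T$ and $L^\reg\times_\fc(T/s_\al)$, because the natural maps
are finite and birational with normal target. So sheaves on $X_L^\reg$ are the
same as $\ul S$-modules on $L^\reg$. Every coset $t(U\cap L)$ contains a regular
element, and a generic one consists of regular elements. Therefore
\par\medskip\noindent
(3.2.1) \ The complement of $X_L^\reg$ in $X_L$ has codimension at least two.

\para
Let $\cB$ be the category of $J$-equivariant $S\otimes_{k[\fc]}S$-modules which
are finitely generated and projective as left $S$-modules. It is monoidal under
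$\otimes_S$. Let $Q$ be the fraction field of $S$. Over $Q$, the action of $J$
on the fibres of the $\cO(\nu)$ identifies $J$ with $T$, compatibly with $W_L$.
So for $M\in\cB$, the space $Q\otimes_SM$ is graded by $\wt W_L$. Its part of
degree $t_\nu w$ consists of the $\xi$ of $J$-weight $\nu$ such that
$\xi a=w(a)\xi$ for $a\in S$. Degrees multiply in tensor products. Since $J$ is
flat, equivariance can be tested over $Q$. Hence
\par\medskip\noindent
(3.3.1) \ A bimodule map between objects of $\cB$ is $J$-equivariant if and only
if it preserves the grading.
\par\medskip\noindent
The section $\sigma$ of $J$ corresponds to the generic point of $T$. Hence
\par\medskip\noindent
(3.3.2) \ The section $z\sigma$ of $J$ acts in degree $t_\nu w$ as left
multiplication by $\nu(z)e^\nu$.
\par\medskip
Let $Q[\wt W_L]=\bigoplus_wQ\delta_w$ be the twisted group algebra, where
translations act trivially on $Q$. For a reflection $s\in\wt W_L$ with linear
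part $s_\beta$, put
\[
\partial_s=(1-e^{-\beta})^{-1}(1-e^{-\beta}\delta_s),\qquad
H_s=S\oplus S\partial_s .
\]
The bimodule $H_s$ does not depend on the sign of $\beta$.

Over $L^\reg$, the kernel of an $L$-functor is of the form $\ul M$ with
$M\in\cB$. We call $M$ its \emph{type}. The type of $\cO(\nu)\otimes-$ is
$S\delta_{t_\nu}$. The type of $\Xi_\al$ is $S\otimes_{S^{s_\al}}S$, which is
isomorphic to $H_{s_\al}$ by $a\otimes b\mapsto a\partial_{s_\al}b$. By (1.3.2),
$\Psi_\al^{\pm1}$ has type $S\delta_{s_\al}$. Consequently a lift of $w$ has
type $S\delta_w$, and the functor $\Xi_s$ of Lemma 2.2 has type $H_s$.

\begin{prop}
There exist an alcove $\fa$ of $G$, contained in an alcove $\fa_L$ of $L$, an
$L$-functor $\Theta$ and an algebra $H$ in $\cB$ such that
\begin{enumerate}
\item $\Theta$ preserves $\cT_\fa$ on $X_G$ and $\cT_{\fa_L}$ on $X_L$;
\item $H$ is a direct summand in $\cB$ of the type of $\Theta$;
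\item $zv$ has an orbit of length $m$ on the set of isomorphism classes of
simple modules of the fibre of $\ul H$ at $v$.
\end{enumerate}
\end{prop}

\begin{proof}
In each case we choose a point $y_0\in\mathbf R\Phi_L$, and then a point
$y\in y_0+V^{W_L}$ with $\pr y\beta\notin\mathbf Z$ for all
$\beta\in\Phi\setminus\Phi_L$. We take an alcove $\fa$ having $y$ in its
closure. In case (a), take $y_0=0$, $\Theta=\mathrm{id}$ and $H=S$.

Consider case (c). Let $y_0$ be the barycentre of an alcove of $\Phi_L$. Then
$y\in\fa$. The stabilizer of $\fa_L$ in $\wt W_L$ is isomorphic to
$\Lambda/\mathbf Z\Phi_L$. Its torsion subgroup is dual to $Z(L)/Z(L)^0$. Let
$\omega=t_\nu w$ be a generator of this subgroup. It has order $m$ and fixes
$y$, and $\nu(z)$ is a primitive $m$-th root of unity in $k$. Let $\Theta$ be
the direct sum of lifts of $1,\omega,\dots,\omega^{m-1}$ at $y$, formed with
simple roots of $L$. Then (i) holds, and the type of $\Theta$ is the algebra
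$H=\bigoplus_iS\delta_{\omega^i}$. It has $m$ modules of dimension one on which
$S$ acts by evaluation at $1\in T$. By (3.3.2), $zv$ permutes them cyclically.

Consider case (b). Let $\Lambda_L\subset\mathbf R\Phi_L$ be the weight lattice
of $\Phi_L$. There is a unique simple coroot with coefficient $m$ in the highest
coroot of $\Phi_L$. Let $my_0\in\Lambda_L$ be the corresponding fundamental
weight. In the order of the list (b), the root system
$\Phi_y=\{\beta\mid\pr y\beta\in\mathbf Z\}$ is of type
\begin{equation*}\tag{3.4.1}
2A_1,\qquad4A_1,\qquad3A_2,\qquad2A_3+A_1 .
\end{equation*}
We embed its Weyl group $W_y$ in $\wt W_L$ by $w\mapsto t_{y_0-wy_0}w$. It is a
Coxeter group, generated by the reflections in the walls of $\fa$ through $y$.
These are also walls of $\fa_L$. Let $s_1\cdots s_r$ be a reduced expression for
the longest element of $W_y$, and put $\Theta=\Xi_{s_1}\cdots\Xi_{s_r}$. The
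moves in the proof of Lemma 2.2 serve for $L$ and $G$ simultaneously, so (i)
holds. The type of $\Theta$ is $H_{s_1}\otimes_S\cdots\otimes_SH_{s_r}$.

Let $\Lambda_y\supset\Lambda_L$ be the weight lattice of $\Phi_y$, and let
$\Lambda_0$ be the orthogonal projection of $\Lambda$ to $V^{W_L}$. Put
$\wt\Lambda=\Lambda_y\oplus\Lambda_0$, $\wt S=k[\wt\Lambda]$ and
$\wt S_0=\wt S^{W_y}$. Define the operators $\partial_{s_i}$ using a base of
$\Phi_y$, and put $\partial=\partial_{s_1}\cdots\partial_{s_r}$. It is classical
that $\wt S$ is free over $\wt S_0$ and that the pairing
$(a,b)\mapsto\partial(ab)$ is perfect (see [HLS]; only type $A$ is needed here).
Thus
\begin{equation*}\tag{3.4.2}
\wt S\otimes_{\wt S_0}\wt S\ \xrightarrow{\ \sim\ }\
\wt H:=\End_{\wt S_0}(\wt S),\qquad a\otimes b\mapsto a\partial b .
\end{equation*}
The group $W_y$ acts trivially on $\wt\Lambda/\Lambda$. So $\wt S$ and $\wt H$
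are graded by $\wt\Lambda/\Lambda$. We define $H$ as the part of $\wt H$ of
degree $0$. It is a subalgebra of $Q[W_y]$ containing all $H_{s_i}$, and
$\wt H=\wt S\otimes_SH$.

Put $\wt H_s=\wt S\oplus\wt S\partial_s$. The ring $\wt S_0$ is central in
$\wt H_{s_1}\otimes_{\wt S}\cdots\otimes_{\wt S}\wt H_{s_r}$. By (3.4.2), the
multiplication map from this bimodule to $\wt H$ has the section
$a\partial b\mapsto a\partial_{s_1}\otimes\cdots\otimes\partial_{s_r}b$. Taking
parts of degree $0$ shows that $H$ is a bimodule summand of the type of
$\Theta$. Distinct elements of $W_y$ have distinct linear parts, so all the
bimodule maps here preserve the grading by $\wt W_L$. By (3.3.1), $H$ is a
summand in $\cB$, and its unit and multiplication are $J$-equivariant. This
proves (ii).

For (iii), put $\Gamma=\wt\Lambda/(\Lambda+\Lambda_0)$. Since $\Lambda$ projects
onto $\Lambda_L$, we have $\Gamma=\Lambda_y/\Lambda_L$, and $y_0$ has order $m$
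in $\Gamma$. Let $\mathfrak m\subset\wt S_0$ be the kernel of evaluation at $1$.
Every component in (3.4.1) is of type $A_{N-1}$ with $N$ a power of $p$. So the
degrees $\binom Ni$ of the fundamental characters vanish in $k$. Hence
$\mathfrak m$ is generated by the fundamental characters themselves, together
with the $e^\la-1$ for $\la\in\Lambda_0$. These elements are homogeneous for
$\Gamma$. Thus
\[
\wt S/\mathfrak m\wt S=\bigoplus_{\gamma\in\Gamma}N_\gamma .
\]
The units $e^\la$ permute the $N_\gamma$ transitively, so all of them are
non-zero. The map $\wt H\to\End_k(\wt S/\mathfrak m\wt S)$ is surjective and
$\Gamma$-graded. The part of $\wt H$ of $\Gamma$-degree $0$ is $k[\Lambda_0]H$,
and $\Lambda_0$ acts trivially. Therefore $H$ maps onto
$\prod_\gamma\End_k(N_\gamma)$. So the $N_\gamma$ are pairwise non-isomorphic
simple modules of the fibre of $\ul H$ at $v$. By (3.3.2), $\sigma$ acts on $H$
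as conjugation by $e^{y_0}$. This shifts the index $\gamma$ by $y_0$, and (iii)
follows.
\end{proof}

\para
Choose a tilting bundle $E\in\cT_{\fa_L}$ on $X_L$, with restriction $E^\reg$ to
$X_L^\reg$. Put
\[
R_0=\End_{X_L}(E),\qquad M=\Hom_{X_L}(E,\Theta E),\qquad
R=\End_{\ul H}(\ul H\otimes_{\ul S}E^\reg).
\]
Then $R_0\to R$ is a homomorphism of $L$-equivariant $k[L]$-algebras. By Theorem
2.4 and Proposition 3.4 (i), $\Theta E$ is a vector bundle and
$\Ext^i_{X_L}(E,\Theta E)=0$ for $i>0$. By (3.2.1), $M$ can be computed on
$X_L^\reg$. Also $R=\Hom_{\ul S}(E^\reg,\ul H\otimes_{\ul S}E^\reg)$. So
Proposition 3.4 (ii) gives
\par\medskip\noindent
(3.5.1) \ $R$ is a direct summand of $M$ as an equivariant $R_0$-bimodule. In
particular, it is finite over $k[L]$.
\par\medskip\noindent
Over $L^\reg$, the algebra $R$ is equivariantly Morita equivalent to $\ul H$.
Write $R_g$ for the fibre of $R$ at $g\in L$. By Proposition 3.4 (iii),
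\par\medskip\noindent
(3.5.2) \ $zv$ has an orbit of length $m$ on the set of simple $R_v$-modules.
\par\medskip
Let $\cR_0$, $\mathscr M$ and $\cR$ be the pull-backs of $R_0$, $M$ and $R$ to
$Z=G\times^PP$. Modules over them are right modules.

\begin{prop}
There are a finite $k[G]$-algebra $R_G$ and a $k[G]$-linear equivalence of
enhanced derived categories $D^b\Coh(Z,\cR)\simeq D^b(\text{\rm mod-}R_G)$.
\end{prop}

\begin{proof}
A tilting bundle on a smooth variety which is projective over an affine variety
gives a derived equivalence with its endomorphism algebra. This equivalence
matches the bounded coherent complexes on the two sides [HV, Theorem 7.6]. The
pull-back $E'$ of $E$ to $X_G$ is a tilting bundle over each affine open subset
of $Z$. Hence $h(\cF)=\tau_*\mathscr Hom(E',\cF)$ defines an equivalence
$D_{\rm qc}(X_G)\simeq D_{\rm qc}(Z,\cR_0)$. Since $\Theta$ is given by a kernel
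relative to $Z$, there is a natural map
$h(\cF)\otimes_{\cR_0}\mathscr M\to h(\Theta\cF)$. It is an isomorphism for the
local generator $\cF=E'$, hence for all $\cF$.

Choose a tilting bundle $E_G\in\cT_\fa$ on $X_G$, and put
$\mathscr G=h(E_G)\otimes_{\cR_0}\cR$. For $\cF\in D_{\rm qc}(Z,\cR)$ we have
\begin{equation*}\tag{3.6.1}
\RHom_\cR(\mathscr G,\cF)=\RHom_{X_G}(E_G,h^{-1}\cF).
\end{equation*}
So $\mathscr G$ is a compact generator. By (3.5.1),
$\RHom_\cR(\mathscr G,\mathscr G)$ is a direct summand of
$\RHom_{X_G}(E_G,\Theta E_G)$. By Theorem 2.4 and Proposition 3.4 (i), the
latter is a finite $k[G]$-module placed in degree $0$. Thus (3.6.1) is an
equivalence onto the derived category of $R_G=\End_\cR(\mathscr G)$. Its
right-hand side is bounded and coherent exactly when $\cF$ is.
\end{proof}

\section{Cohomology of generalized Springer fibres}

\para
Fix a prime $l\ne p$. We normalize an intersection cohomology complex so that
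its local system lies in degree $0$. We give it a Weil structure, over a large
finite field, for which this local system has weight $0$. For a complex $K$ with
a Weil structure, consider the condition
\par\medskip\noindent
(P) \ Every stalk $\cH^i_xK$ is zero for odd $i$, and is pure of weight $i$ for
even $i$.
\par\medskip
Let $G$ be any connected reductive group. Let $(L,C_1,\cE_1)$ be a cuspidal
datum: $L$ is a Levi subgroup of a parabolic subgroup $P$, and $\cE_1$ is a
cuspidal local system on the unipotent class $C_1$ of $L$. For a unipotent
element $u\in G$ and a unipotent class $C'$ of $L$, put
\[
Y_{u,C'}=\{xP\in G/P\mid x^{-1}ux\in C'U_P\}.
\]
Equivariant sheaves on $C'$ pull back to $Y_{u,C'}$. Let $K$ be the direct image
with compact supports of $\cE_1$ under $G\times^P(C_1U_P)\to G$. Then
$\cH^i_uK=H^i_c(Y_{u,C_1},\cE_1)$. As $\cE_1$ is clean [L3], $K$ is a proper
direct image of a pure complex, so it is pure of weight $0$. By [L1, 6.5],
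\[
K\simeq\bigoplus V_{C,\cE}\otimes\IC(\bar C,\cE)[-2d_C],\qquad
2d_C=2\dim U_P+\dim C_1-\dim C,
\]
where $(C,\cE)$ runs over the block of $(L,C_1,\cE_1)$ and $d_C\in\mathbf Z$.
Each $V_{C,\cE}$ is non-zero and pure of weight $2d_C$. Hence
\par\medskip\noindent
(4.1.1) \ $K$ satisfies (P) if and only if every $\IC(\bar C,\cE)$ in the block
does.

\para
Let $G$ be simply connected of exceptional type, with $p$ bad. For $g\in L$, put
$A_L(g)=Z_L(g)/Z_L(g)^0$. We use the following part of the classification of
cuspidal data ([L1, \S15], [Spa2]).
\par\medskip\noindent
(4.2.1) \ If $(L,C_1,\cE_1)$ is a cuspidal datum with $L\ne G$, then $L$ is as
in 3.1 and $C_1$ is the regular unipotent class. The group $A_L(v)$ is cyclic of
order $m$, generated by $zv$, and $\cE_1$ corresponds to a faithful character of
it.
\par\medskip\noindent
We deduce
\par\medskip\noindent
(4.2.2) \ If $v'\in L$ is unipotent and not regular, then no primitive $m$-th
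root of unity is an eigenvalue of $zv'$ in a representation of $A_L(v')$.
\par\medskip\noindent
Indeed, an irreducible representation of $A_L(v')$ occurs in
$H^*_c(Y_{v',C_2},\cE_2)$ for some cuspidal datum $(L_2,C_2,\cE_2)$ of $L$. We
have $L_2\ne L$ because $v'$ is not regular. The element $zv'$ acts trivially on
$Y_{v',C_2}$. It acts on $\cE_2$ by the scalar by which $zv_2$ acts on the stalk
at $v_2\in C_2$. By (4.2.1), either $L_2=T$ and the scalar is $1$, or
$(L,L_2)=(E_7,D_4)$ and the scalar is $-1$. In the latter case $m=4$.

\para
We recall some $K$-theory. Let $Y$ be a quasi-projective $k$-scheme and
$\mathscr A$ a coherent sheaf of algebras on $Y$. Take the $K$-theory spectrum
of the category $\Coh(Y,\mathscr A)$, and localize it with respect to $K(1)$ at
$l$. (This is the $l$-adic theory with the Bott element inverted.) We write
$\bK_n(Y,\mathscr A)$ for its $n$-th homotopy group tensored with $\Ql$, and put
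$\bK_n(Y)=\bK_n(Y,\cO_Y)$. Localization, d\'evissage and invariance under
enhanced derived equivalences hold for these groups, since they hold for the
spectra ([Q], [TT]). Thomason's comparison and Riemann--Roch theorems [T1, T2]
give an isomorphism with Borel--Moore homology,
\begin{equation*}\tag{4.3.1}
\bK_n(Y)\simeq\bigoplus_iH^{BM}_{2i+n}(Y,\Ql)(-i).
\end{equation*}
It commutes with automorphisms of $Y$, and it sends the class of a coherent
sheaf to a linear combination of classes of algebraic cycles.

We also need the following standard fact.
\par\medskip\noindent
(4.3.2) \ If $\mathscr A$ is an Azumaya algebra on $Y$, the forgetful map
$\bK_n(Y,\mathscr A)\to\bK_n(Y)$ is an isomorphism.
\par\medskip\noindent
In fact, both composites with $-\otimes\mathscr A$ are given by tensoring with a
vector bundle of positive rank. The class of such a bundle is invertible in
$K_0(Y)\otimes\mathbf Q$.

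\begin{thm}
Let $G$ be semisimple and simply connected. Assume that $L=T$, or that
$(L,C_1,\cE_1)$ is as in {\rm(4.2.1)}. Then $K$ satisfies {\rm(P)}.
\end{thm}

\begin{proof}
Let $u\in G$ be unipotent, and let $Y$ be the reduced fibre of $Z\to G$ over
$u$. It is the disjoint union of the $Y_{u,C'}$, and $Y_{u,C_1}$ is open in it.
We keep the symbol $\cR$ for the ordinary restriction of $\cR$ to subvarieties.

The equivalence of Proposition 3.6 is $k[G]$-linear. So it matches complexes
supported on $Y$ with complexes supported at $u$. The finitely generated
$R_G$-modules supported at $u$ have finite length, and finitely many of them are
simple. By d\'evissage on both sides, the $K$-theory spectrum of $\Coh(Y,\cR)$
is a finite sum of copies of that of $k$. Applying (4.3.1) to a point, we obtain
\par\medskip\noindent
(4.4.1) \ $\bK_1(Y,\cR)=0$, and $\bK_0(Y,\cR)$ is spanned by classes of coherent
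$\cR$-modules.
\par\medskip
Let $C'$ be a unipotent class of $L$. The largest nilpotent ideal of $R|_{C'}$
is $L$-stable. The quotient by it is generically semisimple, so it is an Azumaya
algebra over its centre on a dense open subset. By homogeneity this holds on all
of $C'$. The centre defines a finite equivariant map $\wt C'\to C'$, whose
points over $v'\in C'$ are the simple $R_{v'}$-modules. Let $\mathscr L_{C'}$ be
the direct image of $\Ql$. It is the local system attached to the permutation
action of $A_L(v')$ on these modules. Let $\wt Y_{C'}\to Y_{u,C'}$ be the
pull-back of $\wt C'\to C'$. By d\'evissage and (4.3.2),
\begin{equation*}\tag{4.4.2}
\bK_n(Y_{u,C'},\cR)\simeq\bK_n(\wt Y_{C'}).
\end{equation*}
By (4.3.1), this space is dual to
$\bigoplus_iH_c^{2i+n}(Y_{u,C'},\mathscr L_{C'})(i)$.

The element $zu\in G$ has finite order. It fixes $Y$ pointwise and acts on
$\cR$. At a point $xP$ with $x^{-1}ux\in v'U_P$, it acts on the fibre $R_{v'}$
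as $zv'$. The isomorphisms (4.4.2) and the localization sequences commute with
this action. Let $\zeta\in\Ql$ be a primitive $m$-th root of unity, and denote
the $\zeta$-eigenspace of $zu$ by a subscript. By (4.2.2), we have
$\bK_n(Y_{u,C'},\cR)_\zeta=0$ for all $n$ if $C'\ne C_1$. (For $L=T$ there is no
such $C'$.) Hence restriction gives
\[
\bK_n(Y,\cR)_\zeta\simeq\bK_n(\wt Y_{C_1})_\zeta .
\]
By (4.4.1) and (4.3.1), $H^{BM}_j(\wt Y_{C_1},\Ql)_\zeta$ is zero for odd $j$,
and for even $j$ it lies in the span of algebraic cycles. Every cycle is defined
over a finite field. So the dual eigenspace in
$H^j_c(Y_{u,C_1},\mathscr L_{C_1})$ is zero for odd $j$, and pure of weight $j$
for even $j$.

By (3.5.2), $\mathscr L_{C_1}$ contains the local system of the regular
representation of $A_L(v)$. Thus $\cE_1$ is a direct summand of
$\mathscr L_{C_1}$, and $zu$ acts on its pull-back by a primitive $m$-th root of
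unity. Therefore $H^j_c(Y_{u,C_1},\cE_1)$ is a direct summand of one of the
eigenspaces just considered.
\end{proof}

\section{Classical groups in characteristic two}

\para
Let $p=2$. In this section $V$ is a vector space of even dimension over $k$,
with a non-degenerate alternating or quadratic form. Its isometry group $I(V)$
is $Sp(V)$ or $O(V)$. We recall the results we need from [Spa1, I.2] and [LS];
see also [S1].

A unipotent class of $I(V)$ is determined by the sizes
$\la_1\ge\la_2\ge\cdots$ of the Jordan blocks of an element $u$, together with a
function $\varepsilon$ on the even parts. Here $\varepsilon(j)=1$ if
$((u-1)^{j-1}x,x)\ne0$ for some $x\in\ker(u-1)^j$, and $\varepsilon(j)=0$
otherwise. The component group $A(u)$ of the centralizer of $u$ in $I(V)$ is an
elementary abelian $2$-group. It has a generator $a_i$ for each $i$ such that
$\la_i$ is odd or $\varepsilon(\la_i)=1$. This generator is represented on the
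corresponding orthogonal summand of $V$. The relations identify certain $a_i$
and $a_j$ with $|\la_i-\la_j|\le2$, and for $Sp(V)$ they kill the $a_i$ with
$\la_i\le2$. For a character $\rho$ of $A(u)$, put
\[
d(u,\rho)=\sum_{i\,:\,\rho(a_i)=-1}(-1)^i .
\]

Let $u\in I(V)^0$. The entries of the symbol of $(u,1)$ alternate between the
two rows. The symbol of $(u,\rho)$ is obtained by moving the entries with
$\rho(a_i)=-1$ to the other row. The block is determined by the defect of the
symbol. Thus
\par\medskip\noindent
(5.1.1) \ The pair for $I(V)^0$ defined by $(u,\rho)$ is in the principal block
(the block with $L=T$) if $d(u,\rho)=0$.
\par\medskip
Let $V_0$ be a space of the same kind as $V$, of even dimension $N>\dim V+2$.
Let $b\in I(V_0)$ be unipotent with a single Jordan block. Put $V'=V\perp V_0$
and $u'=u\oplus b$. Then $A(u')=A(u)\times\mathbf Z/2$. The new generator has
index $1$, and the old indices increase by one.

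\begin{lem}
Let $\rho'$ be a character of $A(u')$, and $\rho$ its restriction to $A(u)$. Let
$(C',\cE')$ and $(C,\cE)$ be the corresponding pairs for $I(V')$ and $I(V)$. If
$\IC(\bar C',\cE')$ satisfies {\rm(P)}, then so does $\IC(\bar C,\cE)$.
\end{lem}

\begin{proof}
Let $\Omega$ be the variety of $g\in I(V')$ with $(g-1)^N=0$ and
$(g-1)^{N-1}\ne0$. Then $\Omega\cap\bar C'$ is open in $\bar C'$. Let
$\hat\Omega\subset\Omega\times V'$ be the open set of pairs $(g,x)$ with
$(g-1)^{N-1}x\ne0$.

For such a pair, $g$ has exactly one Jordan block of size $N$. So the image of
$(g-1)^{N-1}$ is a line, and its orthogonal is $\ker(g-1)^{N-1}$. Hence
$((g-1)^{N-1}x,x)\ne0$. Every non-zero $g$-stable subspace of $k[g]x$ contains
$(g-1)^{N-1}x$. It follows that $k[g]x$ is non-degenerate, of dimension $N$. The
non-degenerate subspaces of dimension $N$ form one orbit of $I(V')$, and $g$ may
act on $(k[g]x)^\perp$ as any unipotent isometry. Therefore
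\[
\hat\Omega\simeq I(V')\times^{I(V)\times I(V_0)}
\bigl(I(V)_{\rm uni}\times\hat C_b\bigr).
\]
Here $\hat C_b$ is the smooth variety of pairs formed by a conjugate of $b$ and
a cyclic vector for it. We obtain a smooth map
$I(V')\times I(V)_{\rm uni}\times\hat C_b\to\Omega$.

Adding $b$ does not change $\varepsilon(j)$ for $j<N$. So the inverse image of
$C'$ is $I(V')\times C\times\hat C_b$. The pull-back of $\cE'$ is the external
product of $\cE$ with local systems of rank one on the other two factors. Smooth
pull-back commutes with intermediate extension. Hence every stalk of
$\IC(\bar C,\cE)$ is a stalk of $\IC(\bar C',\cE')$, up to a twist of weight
$0$.
\end{proof}

\begin{prop}
If $p=2$ and $G=I(V)^0$, then every $\IC(\bar C,\cE)$ satisfies {\rm(P)}.
\end{prop}

\begin{proof}
Since $A(u)$ is abelian, each such complex is a direct summand of the complex
attached to a pair $(u,\rho)$ for $I(V)$. Add two large Jordan blocks in
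succession, as in 5.1. The new element again lies in the identity component, and
the old indices keep their parity. Extending $\rho$ suitably to the two new
generators, we can change $d(u,\rho)$ by $+1$ or by $-1$. After finitely many
such steps we reach $d=0$. By (5.1.1), the resulting pair is in the principal
block. It satisfies (P) by Theorem 4.4, applied to the simply connected cover,
and (4.1.1). Now apply Lemma 5.2 repeatedly.
\end{proof}

\section{Purity and generalized Green functions}

We can now prove the main result. A character sheaf is shifted and normalized as
in 4.1.

\begin{thm}
Let $G$ be a connected reductive group over $k$, where $p$ is any prime. Let $A$
be a character sheaf on $G$, or the complex $\IC(\bar C,\cE)$ of an irreducible
equivariant local system on a unipotent class. Then $\cH^iA=0$ for odd $i$, and
$\cH^i_gA$ is pure of weight $i$ for all $i$ and all $g\in G$.
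\end{thm}

\begin{proof}
First let $A=\IC(\bar C,\cE)$. The simply connected cover of $G_{\rm der}$
induces a universal homeomorphism of unipotent varieties, and (P) is preserved
by external products. So we may assume that $G$ is almost simple and simply
connected. If $p$ is good, the assertion is Lusztig's theorem
[L2, 24.6, 24.8]. If $p$ is bad and $G$ is classical, then $p=2$, and $G$ has a
bijective isogeny to $Sp(V)$ or $SO(V)$. Then Proposition 5.3 applies. Finally,
let $p$ be bad and $G$ exceptional. If $(C,\cE)$ is cuspidal, then $A$ is the
extension of $\cE$ by zero [L3]. Otherwise we apply (4.2.1), Theorem 4.4 and
(4.1.1).

Now let $A$ be a character sheaf. By [L2, 4.3, 4.4] and cleanness, $A$ is a
direct summand of the direct image $K$ with compact supports of $\cE$ under
$G\times^P(\Sigma U_P)\to G$. Here $(\Sigma,\cE)$ is a cuspidal pair of a Levi
subgroup $L$, and $\Sigma/Z(L)^0$ is an isolated class. The complex $K$ is pure
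of weight $0$, so it is enough to prove (P) for $K$.

The stalk of $K$ at $g$ is the cohomology with compact supports of
$\{xP\mid x^{-1}gx\in\Sigma U_P\}$, with coefficients in $\cE$. Let $g=su$ be
the Jordan decomposition, and put $G_s=Z_G(s)^0$. This variety lies in
$(G/P)^s$, which is a disjoint union of finitely many partial flag varieties of
$G_s$. Its intersection with each of them is a disjoint union of varieties
$Y_{u,C'}$ for the group $G_s$. On each of these, $\cE$ is the pull-back of a
direct sum of cuspidal local systems on $C'$ ([L2, 7.11 and the proof of 8.5]).
So (P) follows from the first case and (4.1.1), applied to $G_s$.
\end{proof}

\para
Let $F$ be a split Frobenius map of $G$ over $\mathbf F_q$. Replacing $F$ by a
power, we assume that it fixes all pairs and all cuspidal data, and that it acts
trivially on the relative Weyl groups. Let $\iota=(C,\cE)$ and
$\iota'=(C',\cE')$, with Weil structures normalized as in [L2, 24.2]. Expand the
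characteristic function of $\IC(\bar C,\cE)$ with respect to $F^n$ in terms of
the characteristic functions of local systems. The coefficient of that of $\cE'$
is $p_{\iota,\iota'}(q^n)$, where $p_{\iota,\iota'}(t)$ is the polynomial given
by the Lusztig--Shoji algorithm ([L2, 24.4], [L3], [S2, (5.15.1)]). The next
result extends [L2, 24.8] to all $p$.

\begin{thm}
In every characteristic,
\[
p_{\iota,\iota'}(t)=\sum_{i\ge0}
\bigl[\,\cH^{2i}\IC(\bar C,\cE)|_{C'}:\cE'\,\bigr]\,t^i .
\]
In particular, all these polynomials have non-negative coefficients.
\end{thm}

\begin{proof}
Put $M^j=\Hom(\cE',\cH^j\IC(\bar C,\cE)|_{C'})$, and let $\varphi$ be its
Frobenius automorphism. By Theorem 6.1, $M^j=0$ for odd $j$. Hence
\[
p_{\iota,\iota'}(q^n)=\sum_i\Tr(\varphi^n,M^{2i})\qquad(n\ge1).
\]
The functions $n\mapsto c^n$, for $c\ne0$, are linearly independent. So the
eigenvalues of $\varphi$ on $\bigoplus_iM^{2i}$ are powers of $q$, and the
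multiplicity of $q^i$ is the coefficient of $t^i$ in $p_{\iota,\iota'}(t)$. By
purity, the generalized eigenspace for $q^i$ is exactly $M^{2i}$.
\end{proof}

\begin{cor}
Assume that the Schubert variety of $w\in W$ is rationally smooth, and let
$g\in G$. The variety of Borel subgroups $B'$ such that $(B',gB'g^{-1})$ has
relative position $\le w$ has pure cohomology.
\end{cor}

\begin{proof}
As $g$ varies, these varieties are the fibres of a proper map from a rationally
smooth variety to $G$. The direct image of $\Ql$ is pure, and its perverse
constituents are character sheaves by definition. By Theorem 6.1 it is pointwise
pure.
\end{proof}

\rem
For $Sp_{2n}$ in characteristic two, Theorem 6.3 and [S2, Theorem 5.9] show that
the modified Kostka functions of the symbols with $e=4$, $\mathbf s=(0,2)$ are,
up to the factor $t^{a(\varLambda)}$, Poincar\'e polynomials of local
intersection cohomology. This holds for every odd defect. The proof of Theorem
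6.1 relies on the classification of cuspidal data through (4.2.1) and (5.1.1).
It does not cover disconnected groups, or Lie algebras in bad characteristic.

\end{document}
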